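\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\BP}{\mathbb P}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CX}{\mathcal X}
\newcommand{\Mnaive}{{\rm M}^{\rm naive}}
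\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Nrd}{{\rm Nrd}}
\newcommand{\Trd}{{\rm Trd}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\ov}{\overline}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}

\title[Exotic good reduction and Kodaira vanishing]{Exotic good reduction of Shimura varieties and the failure of Kodaira vanishing for liftable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Kodaira vanishing can fail for a smooth polarized variety in characteristic $p$ which lifts to characteristic zero. This gives a negative answer to a question going back to Raynaud. Examples exist for every odd prime $p$, in every dimension $d\geq 3$ and in every degree $2\leq i<d$. They lift to the ramified quadratic extension of the Witt vectors, so the vanishing theorem of Deligne--Illusie--Raynaud fails at the smallest possible ramification, however large $p$ is. The basic examples are compact Shimura threefolds of PEL type D at a prime of exotic good reduction. Their special fibers carry a contact structure, and we deduce that they have mod $p$ modular forms of weight above the canonical weight which do not lift.
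\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The singularities of an integral model of a Shimura variety with parahoric level are those of its local model \cite{RZ}. For PEL type D, Yang, Zachos and Zhao \cite{YZZ1} recently completed the proof that the spin condition of Pappas--Rapoport \cite{PR} defines flat local models, and they have since constructed semi-stable and regular modifications \cite{YZZ2,YZZ3}. One purpose of good models is to carry cohomological theorems from characteristic zero to the special fiber. At hyperspecial level this works well. For compact Shimura varieties of PEL type, Lan and Suh \cite{LS} proved vanishing, torsion-freeness and liftability for the coherent cohomology in suitably regular weights that are small compared with $p$.

A few local models are smooth although the group is ramified. This is called \emph{exotic good reduction}. It occurs for even unitary groups \cite[\S 5.3]{PR} and for the quasi-split orthogonal groups of \cite[\S 6.1]{YZZ1}; see He--Pappas--Rapoport \cite{HPR} for the classification. In this paper we show that these smooth models behave very differently from the hyperspecial ones, and we use them to settle a general question on vanishing theorems.

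Let $X$ be a smooth projective variety of dimension $d$ over a perfect field $k$ of characteristic $p$, and let $L$ be an ample line bundle. Raynaud \cite{Ra} showed that the Kodaira vanishing
\begin{equation}\label{eq:kodaira}
H^i(X,L^{-1})=0\qquad (i<d)
\end{equation}
can fail; further examples are in \cite{LR,Muk,To}. On the other hand, if $X$ lifts to $W_2(k)$, then the theorem of Deligne--Illusie and Raynaud \cite[Corollaire 2.8]{DI} gives
\begin{equation}\label{eq:DI}
H^i(X,\Omega^j_X\otimes L^{-1})=0\qquad (i+j<\min(d,p)).
\end{equation}
A lifting over a ramified discrete valuation ring does not provide a lifting to $W_2(k)$. So \eqref{eq:DI} does not answer the following question, which goes back to \cite{Ra}.

\begin{question}\label{question}
Does \eqref{eq:kodaira} hold whenever $(X,L)$ lifts to characteristic zero?
\end{question}

The companion statement in \cite{DI}, the degeneration of the Hodge--de Rham spectral sequence, is better understood. It fails for ramified liftings by W.~Lang \cite{La}, and for unramified liftings in dimension $p+1$ by Petrov \cite{Pe}. Li \cite{Li} proved a version for small ramification under an additional lifting hypothesis. As far as we know, Question \ref{question} has remained open.

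\subsection{Main results}
Let $p>2$, let $k=\ov{\mathbb F}_p$ and $W=W(k)$, and let $O=W[\sqrt{-p}]$.

\begin{thm}\label{thm:main}
Let $2\leq i<d$. There is a smooth projective $O$-scheme $\CX$ of relative dimension $d$, with geometrically connected fibers, and an ample line bundle $\CL$ on $\CX$, such that the special fiber $(X,L)$ satisfies $H^i(X,L^{-1})\neq 0$.
\end{thm}

Here the ramification index is $2$ and the dimension is independent of $p$. Hence \eqref{eq:kodaira} cannot be recovered by assuming that $p$ is large compared with the dimension and the ramification. In dimension three we obtain a more precise statement.

\begin{thm}\label{thm:D}
There is a PEL datum of type $D_3$, with a lattice chain at $p$, which has the following properties. Let $\CA$ be its moduli scheme over $W$ for any sufficiently small level away from $p$. Let $\CS$ be a connected component of the normalization of $\CA\otimes_WO$, or a connected finite \'etale cover of one. Then $\CS$ is smooth and projective over $O$ of relative dimension $3$, and it has an ample line bundle $\CL$ with $\CL^2\simeq\omega_{\CS/O}$ whose special fiber $(S,L)$ satisfies:
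\begin{enumerate}
\item there is a contact form $\theta\colon L\hookrightarrow\Omega^1_S$;
\item $H^1(S,L^{-m})=0$ for all $m\geq1$, and $H^2(S,L^{-1})\neq0$.
\end{enumerate}
\end{thm}

In the notation of \cite{YZZ1}, the local model of $\CS$ is the spin local model for $n=2$ and $I=\{0\}$. To reach all pairs $(i,d)$ in Theorem \ref{thm:main} we also use unitary groups.

\begin{thm}\label{thm:U}
Let $n\geq4$ be even. There is a smooth projective $O$-scheme $\CS$ of relative dimension $n-1$, whose generic fiber is a connected component of a unitary PEL moduli space of signature $(n-1,1)$, and an ample line bundle $\CL$ on $\CS$, such that $L$ is a subbundle of $\Omega^1_S$ and $H^2(S,L^{-p^r})\neq0$ for some $r\geq0$.
\end{thm}

\begin{remark}
We do not treat $p=2$ or the degree $i=1$, so we obtain no counterexample among surfaces. Our examples also say nothing about unramified liftings in dimension greater than $p$.
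\end{remark}

\subsection{Outline of the proof}
At an exotic prime, the reductive quotient of the parahoric group scheme is smaller than the generic group, but it still acts transitively on the special fiber of the local model; cf.\ \cite{HPR}. In our two cases these are the actions of ${\rm SO}_5$ on $\BP^3$ and of ${\rm Sp}_n$ on $\BP^{n-1}$. Both preserve the classical contact structure, which the generic group does not. The Gauss--Manin connection transports this structure to $S$. The contact form on projective space is a negative line subbundle of $\Omega^1$, but the corresponding automorphic line bundle on $S$ is ample. Thus $\Omega^1_S$ contains an ample line bundle which lifts to $\CS$.

In \S\ref{sec:cartier} we use the Cartier operator to convert such a subbundle into a nonzero class in $H^2$ of a negative line bundle. In dimension at least three this contradicts \eqref{eq:kodaira}. In \S\ref{sec:moduli} we recall what we need about PEL moduli schemes. Theorems \ref{thm:D} and \ref{thm:U} are proved in \S\ref{sec:D} and \S\ref{sec:U}, and Theorem \ref{thm:main} in \S\ref{sec:app}.

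\subsection{Applications}
For a smooth projective threefold over $W$, the higher cohomology of $\omega\otimes\CL$ vanishes by \eqref{eq:DI}, and so all its mod $p$ sections lift. Both statements fail on the exotic models.

\begin{corollary}\label{cor:forms}
Let $(\CS,\CL)$ be as in Theorem \ref{thm:D}, so that $\CL^3\simeq\omega_{\CS/O}\otimes\CL$.
\begin{enumerate}
\item $H^1(\CS,\CL^3)$ is a nonzero torsion $O$-module, and the reduction map on modular forms $H^0(\CS,\CL^3)\to H^0(S,L^3)$ is not surjective.
\item The threefold $S$ does not lift to $W_2(k)$.
\end{enumerate}
\end{corollary}

\subsection{Notation}
We fix $\pi\in O$ with $\pi^2=-p$. The absolute Frobenius of a $k$-scheme is denoted by $F$. For an abelian scheme $A$ we write $\omega_A$ for its bundle of invariant differentials. A subbundle is always locally a direct summand. A \emph{contact form} on a smooth threefold is a line subbundle of $\Omega^1$ whose local generators $\theta$ satisfy $\theta\wedge d\theta\neq0$ at every point.

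\section{Differential forms and the Cartier operator}\label{sec:cartier}

Let $X$ be a smooth projective connected $k$-scheme of dimension at least $2$, and let $L$ be an ample line bundle on $X$. Let $B^1\subset Z^1\subset F_*\Omega^1_X$ be the $\CO_X$-modules of locally exact and of closed forms. By Cartier's theorem \cite[Theorem 7.2]{Ka1} there are exact sequences of $\CO_X$-modules
\begin{gather}
0\to\CO_X\to F_*\CO_X\to B^1\to0,\label{eq:B}\\
0\to B^1\to Z^1\to\Omega^1_X\to0.\label{eq:Z}
\end{gather}
The first half of the next proof is the argument of Tango \cite{Ta}. Descending from a high Frobenius power of $L$ is also how Raynaud proves \eqref{eq:DI}.

\begin{prop}\label{prop:cartier}
Assume that $H^0(X,\Omega^1_X\otimes L^{-p^r})=0$ for all $r\geq1$. Then $H^1(X,L^{-p^r})=0$ for all $r\geq0$, and there is an injection
\[
H^0(X,\Omega^1_X\otimes L^{-1})\hookrightarrow H^2(X,L^{-1}).
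\]
\end{prop}

\begin{proof}
By the projection formula and the assumption, for $r\geq0$ we have
\[
H^0(B^1\otimes L^{-p^r})\subset H^0(Z^1\otimes L^{-p^r})\subset H^0(\Omega^1_X\otimes L^{-p^{r+1}})=0.
\]
Hence \eqref{eq:B} shows that $H^1(L^{-p^r})\to H^1(L^{-p^{r+1}})$ is injective. Since $\dim X\geq2$, these groups vanish for large $r$, by Serre duality and Serre vanishing. So they vanish for all $r\geq0$.

Now tensor both sequences with $L^{-1}$. As $H^0(Z^1\otimes L^{-1})=0$, the boundary map $H^0(\Omega^1_X\otimes L^{-1})\to H^1(B^1\otimes L^{-1})$ of \eqref{eq:Z} is injective. As $H^1(L^{-p})=0$, the boundary map $H^1(B^1\otimes L^{-1})\to H^2(L^{-1})$ of \eqref{eq:B} is injective.
\end{proof}

\begin{corollary}\label{cor:cartier}
If there is a nonzero map $L\to\Omega^1_X$, then $H^2(X,L^{-p^r})\neq0$ for some $r\geq0$.
\end{corollary}

\begin{proof}
The group $H^0(\Omega^1_X\otimes L^{-p^r})$ is nonzero for $r=0$ and zero for large $r$. Take the largest $r$ for which it is nonzero, and apply Proposition \ref{prop:cartier} to $L^{p^r}$.
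\end{proof}

\section{Integral moduli schemes and local models}\label{sec:moduli}

\subsection{The moduli schemes}
Let $(B,*,V,\pair{\ ,\ },h)$ be a PEL datum over $\BQ$. In our examples $B\otimes\BQ_p$ is an algebra of $\nu\times\nu$ matrices over its center, and its standard maximal order is stable under $*$. Let $\varepsilon$ be the first diagonal idempotent. Fix a self-dual chain of lattices for this order in $V\otimes\BQ_p$, and a sufficiently small level $K^p$ away from $p$.

Rapoport and Zink \cite[Definition 6.9]{RZ} attach to these data a quasi-projective moduli scheme of polarized chains of abelian schemes; see also \cite[\S 8.1]{YZZ1} for type D. We write $\CA$ for its base change to $W$ in \S\ref{sec:D}, and to $O$ in \S\ref{sec:U}. Its generic fiber is non-empty, since $h$ defines a complex point.

Fix a member $\Lambda'$ of the chain and put $\Lambda=\varepsilon\Lambda'$. Let $A$ be the universal abelian scheme attached to $\Lambda'$, and set
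\[
\CF=\varepsilon\,\omega_{A^\vee}\ \subset\ \CH=\varepsilon H_1^{\rm dR}(A).
\]
By Morita equivalence, $\omega_{A^\vee}\simeq\CF^{\oplus\nu}$ and ${\rm Lie}\,A\simeq(\CH/\CF)^{\oplus\nu}$. Over a smooth base, $\CH$ carries the Gauss--Manin connection $\nabla$. The action of the center and the pairing defined by a fixed polarization are horizontal. Let $\Mnaive$ be the local model of \cite[Definition 3.27]{RZ}. In our examples it is a closed subscheme of a Grassmannian of $\Lambda$.

The following is the standard comparison with the local model, due to de Jong \cite{dJ} and Rapoport--Zink \cite[Proposition 3.33]{RZ}. We recall the construction because we need part (2).

\begin{lemma}\label{lem:local}
Let $x\in\CA(k)$, with completed local ring $(R,\mathfrak m)$. There is an isomorphism $\tau\colon\CH\otimes R\simeq\Lambda\otimes R$, compatible with the pairing and the center, such that:
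\begin{enumerate}
\item the point $\tau(\CF)\in\Mnaive(R)$ identifies $R$ with a completed local ring of $\Mnaive$;
\item if $S\to\CA$ is a morphism from a smooth $k$-scheme and $\partial$ is a tangent vector at a point above $x$, then $\tau(\nabla_\partial s)=\partial(\tau s)$ for every local section $s$ of $\CH_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $p>2$, the trivializations of the polarized de Rham chain form a torsor $\widetilde\CA\to\CA$ under a smooth group scheme \cite[Theorem 3.16]{RZ}. By the theorems of Serre--Tate and Grothendieck--Messing, the Hodge filtration defines a smooth morphism $\widetilde\CA\to\Mnaive$ of the same relative dimension. A trivialization at $x$ extends to $R/(\mathfrak m^2,\varpi)$ by the crystalline isomorphism, where $\varpi$ is the uniformizer of the base. Lift it to $R$, using the smoothness of the torsor, to obtain $\tau$.

Part (2) holds because $\nabla$ is the connection of the crystal. By Grothendieck--Messing, the map in (1) is bijective on points with values in the dual numbers over $k$. It is therefore given by a surjection of complete local rings. These two rings become isomorphic after adjoining the same number of power series variables. Hence they have the same Hilbert--Samuel function, and the surjection is an isomorphism.
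\end{proof}

\subsection{Properness and ampleness}

\begin{lemma}\label{lem:proper}
The scheme $\CA$ is projective in each of the following cases:
\begin{enumerate}
\item for some prime $\ell\neq p$, the space $V\otimes\BQ_\ell$ has no nonzero totally isotropic $B$-stable subspace;
\item $B$ is a division algebra and $V=B$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the valuative criterion, as in \cite[\S 5]{Ko}. Consider a point of $\CA$ over the fraction field of a discrete valuation ring. After a finite extension, $A$ has semi-abelian reduction. In case (1), the toric part of the rational $\ell$-adic Tate module is $B$-stable and totally isotropic \cite[IX, 2.4]{SGA7}. The level structure identifies the Tate module with $V\otimes\BQ_\ell$, so the toric part is zero. In case (2), the rational character group of the torus is a vector space over $B^{\rm op}$, of $\BQ$-dimension at most $\dim A=\frac12\dim_\BQ B$. So it is zero. In both cases $A$ has good reduction, and the isogenies, endomorphisms, polarization and level structure extend.
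\end{proof}

\begin{lemma}\label{lem:ample}
Let $S\to\CA$ be an unramified morphism from a smooth proper $k$-scheme, and assume that $\det\CH_S$ is trivial. Then $\det\CF_S$ is ample.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:local}, the Kodaira--Spencer map of $A_S$ is injective on every tangent space. By Zarhin's trick \cite[Chapitre IX]{MB}, the abelian scheme $A'=(A_S\times A_S^\vee)^4$ has a principal polarization. So it defines a morphism from $S$ to a coarse Siegel moduli space. Suppose that this morphism contracts a curve. Then $A'$ becomes constant on a finite \'etale cover of the smooth locus of that curve, so the Kodaira--Spencer map of its direct factor $A_S$ vanishes along it. This is impossible, so the morphism is finite. The Hodge line bundle on the Siegel moduli space is ample \cite[V.2.3]{FC}. Hence $\det\omega_{A'}\simeq(\det\CF_S)^{8\nu}$ is ample.
\end{proof}

\section{Threefolds of PEL type D}\label{sec:D}

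\subsection{The PEL datum}
Let $B$ be the algebra of Hamilton quaternions over $\BQ$, which is ramified exactly at $2$ and $\infty$, and let $*$ be its canonical involution. Choose a positive integer $q$ prime to $p$ with $pq\equiv-1\pmod 8$. By the three-squares theorem there are pure quaternions $\alpha_1,\alpha_2,\alpha_3\in B$ of reduced norms $2p$, $2q$ and $1$. On the left $B$-module $V=B^3$ put
\[
\varphi(x,y)=\sum_{i=1}^3x_i\alpha_iy_i^*,\qquad \pair{x,y}=\Trd\,\varphi(x,y).
\]
The form $\pair{\ ,\ }$ is alternating and satisfies $\pair{bx,y}=\pair{x,b^*y}$. Right multiplication by $\alpha_i/\sqrt{\Nrd(\alpha_i)}$ on the $i$-th coordinate defines a $B$-linear complex structure $J$ on $V\otimes\BR$. It preserves the form, and $\pair{x,Jx}>0$ for $x\neq0$. We obtain a PEL datum of type $D_3$.

Identify $B\otimes\BQ_p$ with $M_2(\BQ_p)$, and let $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Since $w^*=-w$, the formula $(x,y)=\pair{x,wy}$ defines a non-degenerate symmetric form on the $6$-dimensional space $\varepsilon(V\otimes\BQ_p)$. The same formula defines a symmetric form on $\CH$.

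\begin{lemma}\label{lem:datum}
\begin{enumerate}
\item $V\otimes\BQ_2$ has no nonzero totally isotropic $B$-stable subspace.
\item There is a lattice $\Lambda\subset\varepsilon(V\otimes\BQ_p)$ such that $\Lambda\otimes W$ has a basis $e_1,e_2,e_1',e_2',f_1,f_2$ whose only nonzero products are
\[
(e_i,e_i')=(e_i',e_i)=1,\qquad (f_1,f_1)=p,\qquad (f_2,f_2)=1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Such a subspace would contain $x\neq0$ with $\Trd(b\,\varphi(x,x))=0$ for all $b$, that is, $\varphi(x,x)=0$. Then the skew-hermitian form $\varphi$ is the sum of a hyperbolic plane and a form $\pair{c}$ of rank one, with $c$ a nonzero pure quaternion. A change of basis multiplies the reduced norm of the Gram matrix by a square, and the hyperbolic plane contributes $1$. Hence $c^2=-\Nrd(c)$ is $-4pq$ times a square. As $-pq\equiv1\pmod8$, we get $c^2=t^2$ with $t\in\BQ_2^\times$. Since $B\otimes\BQ_2$ is a division algebra, $c=\pm t$, which is not pure.

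(2) A direct computation shows that the Gram matrix of $(\ ,\ )$ on the $i$-th summand $\varepsilon M_2(\BQ_p)$ is $-\alpha_iw$, of determinant $\Nrd(\alpha_i)$. So the determinant of the whole space is $4pq$, which has odd valuation. An anisotropic form over $\BQ_p$ has dimension at most $4$, and it has square determinant if the dimension is $4$. Hence our space is the sum of two hyperbolic planes and a diagonal form $\pair{pu,u'}$ with units $u,u'$. Take the corresponding lattice. All units of $W$ are squares.
\end{proof}

We have $p\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. Let $\CA$ be the moduli scheme over $W$ for the self-dual chain generated by $\Lambda'=M_2(\BZ_p)\Lambda$. It is projective by Lemmas \ref{lem:proper}(1) and \ref{lem:datum}(1).

\subsection{An affine chart}
The following computation is the case $I=\{0\}$ of \cite[\S 5]{YZZ1}. The scheme $\Mnaive$ classifies subbundles $\CF$ of rank $3$ of $\Lambda$ such that
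\begin{itemize}
\item[(a)] $\CF$ is totally isotropic, and
\item[(b)] $p\colon\Lambda^\vee\to\Lambda$ sends the annihilator of $\CF$ into $\CF$.
\end{itemize}
Consider first condition (a) alone. The radical of $\Lambda\otimes k$ is spanned by $f_1$, and the quotient is non-degenerate of dimension $5$. So every totally isotropic $3$-plane contains $f_1$. The orthogonal group of the unimodular lattice $f_1^\perp$ is smooth, and its $k$-points act transitively on the totally isotropic planes in $f_1^\perp\otimes k$. Hence an isometry of $\Lambda\otimes W$ moves any $k$-point to $\pair{e_1,e_2,f_1}$. Near this point, $\CF$ has a basis
\begin{equation}\label{eq:chart}
\begin{aligned}
v_i&=e_i+a_{i1}e_1'+a_{i2}e_2'+b_if_2\qquad(i=1,2),\\
v_3&=f_1+c_1e_1'+c_2e_2'+zf_2,
\end{aligned}
\end{equation}
and (a) becomes
\[
a_{ij}+a_{ji}+b_ib_j=0,\qquad c_i+b_iz=0,\qquad z^2+p=0.
\]
With $a=a_{12}$, the chart is $\Spec W[a,b_1,b_2,z]/(z^2+p)$. It is flat over $W$. Condition (b) follows from (a) on the generic fiber, so it holds everywhere.

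By Lemma \ref{lem:local}, the completed local rings of $\CA$ at its $k$-points are
\[
W[[a,b_1,b_2,z]]/(z^2+p).
\]
After base change to $O$ there are two smooth branches $z=\pm\pi$; they correspond to the two spin conditions. Normalization commutes with completion, and $\CA$ is proper. So the normalization of $\CA\otimes_WO$ is smooth and projective over $O$ of relative dimension $3$.

From now on, let $\CS$ be as in Theorem \ref{thm:D}. Its special fiber $S$ is connected and unramified over $\CA$. At each point of $S(k)$ we have formal coordinates $a,b_1,b_2$ on $\CS$, and $\CF$ is given by \eqref{eq:chart} with $z=\pm\pi$.

\subsection{The line bundle}
On $S$ we have $z=c_1=c_2=0$, so $v_3=f_1$. Thus the radical $\CR$ of the form on $\CH_S$ is a line subbundle of $\CF_S$. It is horizontal, since the form is. Put
\[
\ov\CH=\CH_S/\CR,\qquad \CE=\CF_S/\CR,\qquad \CT=\CE^\perp/\CE,\qquad L=\det\CE.
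\]
Then $\ov\CH$ is a bundle of rank $5$ with an integrable connection $\nabla$ and a perfect horizontal symmetric form. The subbundle $\CE$ is totally isotropic of rank $2$. The line bundle $\CT$ inherits a perfect form, so $\CT^2\simeq\CO_S$.

\begin{lemma}\label{lem:L}
The line bundle $L$ extends to an ample line bundle $\CL$ on $\CS$ with $\CL^2\simeq\omega_{\CS/O}$.
\end{lemma}

\begin{proof}
The form gives a map $\CF\to(\CH/\CF)^\vee$ on $\CS$, which is an isomorphism on the generic fiber. In the bases $v_1,v_2,v_3$ of $\CF$ and $e_1',e_2',f_2$ of $\CH/\CF$, its determinant is $z=\pm\pi$. Dividing this determinant by $\pi$ trivializes $\det\CH$. By Lemma \ref{lem:ample}, $\det\CF_S$ is ample.

Moreover $\CR\simeq(\det\ov\CH)^{-1}$ has trivial square, because the form on $\ov\CH$ is perfect. Since $p>2$ and $\CS$ is proper, every $\mu_2$-torsor on $S$ extends to $\CS$. So $\CR$ extends to a line bundle $\widetilde\CR$ with trivial square. Put $\CL=\det\CF\otimes\widetilde\CR^{-1}$. It restricts to $L$, which is ample, and so $\CL$ is ample.

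Finally, the Kodaira--Spencer map $\wedge^2\CF\to\Omega^1_{\CS/O}$, $s\wedge t\mapsto(\nabla s,t)$, is an isomorphism on the generic fiber, because the complex period map is a local isomorphism to the orthogonal Grassmannian. Hence the divisor of its determinant $(\det\CF)^2\to\omega_{\CS/O}$ is a multiple of the principal divisor $S$. This gives $\CL^2\simeq(\det\CF)^2\simeq\omega_{\CS/O}$.
\end{proof}

\subsection{The contact structure}
For local sections $s,t$ of $\CE$ we have $(s,t)=0$. So the $1$-form $(\nabla s,t)$ is $\CO_S$-bilinear and alternating in $s$ and $t$, and it defines a map
\[
\theta\colon L=\wedge^2\CE\longrightarrow\Omega^1_S,\qquad s\wedge t\longmapsto(\nabla s,t).
\]

\begin{prop}\label{prop:contact}
The map $\theta$ is a contact form, and there is an exact sequence
\begin{equation}\label{eq:cotangent}
0\to L\xrightarrow{\ \theta\ }\Omega^1_S\to\CE\otimes\CT^{-1}\to0.
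\end{equation}
\end{prop}

\begin{proof}
Let $y\in S(k)$, and use the coordinates above. By Lemma \ref{lem:local}(2) and the equations of the chart, at the point $y$ we have
\begin{equation}\label{eq:KS}
\nabla v_1=e_2'\otimes da+f_2\otimes db_1,\qquad \nabla v_2=-e_1'\otimes da+f_2\otimes db_2.
\end{equation}
Hence $\theta(v_1\wedge v_2)=da$ at $y$, and $\theta$ is a subbundle. Since $\nabla$ is integrable and the form is horizontal,
\[
d(\nabla s,t)(\partial,\partial')=(\nabla_{\partial'}s,\nabla_\partial t)-(\nabla_\partial s,\nabla_{\partial'}t).
\]
For $s=v_1$ and $t=v_2$, this $2$-form equals $-db_1\wedge db_2$ at $y$. So $\theta$ is a contact form.

Let $D\subset T_S$ be the annihilator of $\theta(L)$. For $\partial\in D$ we have $\nabla_\partial\CE\subset\CE^\perp$. We obtain an $\CO_S$-linear map $D\to\CE^\vee\otimes\CT$. It is an isomorphism by \eqref{eq:KS}, because $f_2$ spans the fiber of $\CT$ at $y$. Dualizing gives \eqref{eq:cotangent}.
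\end{proof}

Lemma \ref{lem:L}, Proposition \ref{prop:contact} and Corollary \ref{cor:cartier} already give a negative answer to Question \ref{question}. To identify the power of $L$, we now bound the line subsheaves of $\Omega^1_S$.

\subsection{The conjugate filtration}

\begin{lemma}\label{lem:hasse}
There is a map $\CE\to F^*\CE$ which is an isomorphism at the generic point of $S$.
\end{lemma}

\begin{proof}
For an abelian scheme over $S$, Verschiebung gives a surjection $H_1^{\rm dR}(A)\to F^*\omega_{A^\vee}$. Its kernel is the conjugate filtration, which is horizontal. This construction is functorial, and the conjugate filtrations of $A$ and $A^\vee$ are the annihilators of each other; see \cite[\S 2.3]{Ka2} and \cite[\S 5.1]{BBM}. Applying $\varepsilon$, we get a surjection $u\colon\CH_S\to F^*\CF_S$ whose kernel $\CC$ is horizontal of rank $3$.

Functoriality for the polarization $A\to A^\vee$ gives two facts. First, $\CC$ is totally isotropic. Second, a section $s$ lies in $\CC^\perp$ if and only if the polarization kills $u(s)$, that is, if and only if $u(s)\in F^*\CR$. By the first fact, $\CC$ contains $\CR$, and $\ov\CC=\CC/\CR$ is a maximal isotropic horizontal subbundle of $\ov\CH$. By the second, $u$ induces a map $\CE\to F^*\CE$ with kernel $\CE\cap\ov\CC^{\perp}$. The line $\ov\CC^{\perp}/\ov\CC$ is anisotropic, and $\CE$ is isotropic. So at the generic point this kernel equals $\CE\cap\ov\CC$.

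Suppose that $s$ is a nonzero rational section of $\CE\cap\ov\CC$. Choose $y\in S(k)$ at which $s$ is regular and nonzero. By \eqref{eq:KS} there is a tangent vector $\partial$ at $y$ with $\nabla_\partial s\equiv f_2$ modulo $\CE$. Then $(\nabla_\partial s,\nabla_\partial s)=1$. But $\nabla_\partial s$ lies in the fiber of $\ov\CC$, which is totally isotropic. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:bound}
We have $H^0(S,\Omega^1_S\otimes L^{-m})=0$ for all $m\geq2$.
\end{prop}

\begin{proof}
We measure degrees with respect to the ample line bundle $L$. The degrees of the torsion-free quotients of $\CE$ of rank one are bounded below. Let $Q$ be such a quotient of minimal degree. Since $F$ is flat, $F^*Q$ is torsion-free of degree $p\deg Q$. By Lemma \ref{lem:hasse}, the composite $\CE\to F^*\CE\to F^*Q$ is nonzero. Its image is a torsion-free quotient of $\CE$ of rank one and of degree at most $p\deg Q$. Thus $\deg Q\leq p\deg Q$, and so $\deg Q\geq0$.

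It follows that every line bundle with a nonzero map to $\CE$ has degree at most $\deg\CE=\deg L$. As $\deg\CT=0$, we get $\Hom(L^m,\CE\otimes\CT^{-1})=0$ for $m\geq2$. Also $\Hom(L^m,L)=0$ for $m\geq2$. Now use \eqref{eq:cotangent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
We have shown that $\CS$ is smooth and projective. The line bundle $\CL$ is given by Lemma \ref{lem:L}, and (1) is Proposition \ref{prop:contact}. By Proposition \ref{prop:bound}, we may apply Proposition \ref{prop:cartier} to $L^m$ for every $m\geq1$. This gives $H^1(S,L^{-m})=0$. For $m=1$ it also shows that $\theta$ has nonzero image in $H^2(S,L^{-1})$.
\end{proof}

\section{The even unitary case}\label{sec:U}

\subsection{The PEL datum}
Let $n\geq4$ be even, and let $E=\BQ(\Pi)$ with $\Pi^2=-p$. Choose a prime that splits in $E$. Let $B$ be the central division algebra of degree $n$ over $E$ with invariants $1/n$ and $-1/n$ at the two places above it, and $0$ elsewhere. It has a positive involution $*$ of the second kind \cite[\S 21]{Mum}. Every $\beta\in B^\times$ with $\beta^*=-\beta$ defines an alternating form on $V=B$:
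\[
\pair{x,y}=\tfrac12{\rm Tr}_{E/\BQ}\Trd(x\beta y^*).
\]

We have $B\otimes\BQ_p\simeq M_n(E_p)$, and $*$ is the adjoint involution of a diagonal hermitian form. Since $p$ is the norm of $\Pi$, we may take its entries to be units. Then $*$ preserves $M_n(\CO_{E_p})$ and fixes $\varepsilon$. The restriction of $\Trd(x\beta y^*)$ to $\varepsilon(V\otimes\BQ_p)=E_p^n$ is a skew-hermitian form, and every such form arises from some $\beta\in B\otimes\BQ_p$ with $\beta^*=-\beta$. Its isometry class, and the signature at infinity, depend on $\beta$ in a locally constant way. By weak approximation in the $\BQ$-vector space $\{\beta^*=-\beta\}$, we can therefore choose $\beta$ so that
\begin{itemize}
\item the signature at infinity is $(n-1,1)$;
\item the form on $E_p^n$ is the sesquilinear extension of a perfect alternating form $\psi$ on a $\BZ_p$-lattice $\Lambda_0$ of rank $n$.
\end{itemize}
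This gives a PEL datum \cite[\S 4]{Ko}. The lattice $\Lambda=\Lambda_0\oplus\Pi\Lambda_0$ satisfies
\begin{equation}\label{eq:form}
\pair{x+\Pi x',y+\Pi y'}=\psi(x,y)+p\,\psi(x',y')\qquad(x,x',y,y'\in\Lambda_0).
\end{equation}
So $\Lambda^\vee=\Pi^{-1}\Lambda$, and the chain $\{\Pi^j\Lambda\}$ is self-dual. Let $\CA$ be the moduli scheme over $O$ for the Morita equivalent chain in $V\otimes\BQ_p$. It is projective by Lemma \ref{lem:proper}(2).

\subsection{The local model}
We recall the description of the flat closure of $\Mnaive$; cf.\ \cite[\S 5.3]{PR}. For an $O$-algebra $R$ we have $\Lambda_R=\Lambda_{0,R}\oplus(\Pi-\pi)\Lambda_{0,R}$. To a line subbundle $N\subset\Lambda_{0,R}$, with $\psi$-orthogonal complement $N^\perp\supset N$, attach the subbundle of rank $n$
\begin{equation}\label{eq:FN}
\CF_N=N\oplus(\Pi-\pi)N^\perp\subset\Lambda_R.
\end{equation}
We recover $N$ as the image of $\CF_N$ in $\Lambda_R/(\Pi-\pi)\Lambda_R=\Lambda_{0,R}$. So $N\mapsto\CF_N$ is a closed immersion of $\BP^{n-1}_O$ into the Grassmannian.

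Suppose that $p$ is invertible in $R$. Then $\Lambda_R$ is the sum of the two eigenspaces $(\Pi\pm\pi)\Lambda_{0,R}$ of $\Pi$. By \eqref{eq:form} they are totally isotropic, and they are paired with each other by $2p\psi$. After replacing $\pi$ by $-\pi$ if necessary, $\Mnaive(R)$ consists of the $\Pi$-stable totally isotropic subbundles which meet these eigenspaces in ranks $1$ and $n-1$ respectively. These are exactly the subbundles $(\Pi+\pi)N\oplus(\Pi-\pi)N^\perp=\CF_N$. Therefore the closure of the generic fiber of $\Mnaive$ is $\BP^{n-1}_O$.

\begin{proof}[Proof of Theorem \ref{thm:U}]
Let $\CS$ be a connected component of the closure of the generic fiber of $\CA$. By Lemma \ref{lem:local}, its completed local rings at $k$-points are those of $\BP^{n-1}_O$, and $\CF$ is given there by \eqref{eq:FN}. So $\CS$ is smooth and projective of relative dimension $n-1$. The image $\CM$ of $\CF$ in $\CH/(\Pi-\pi)\CH$ is a line subbundle. Put $\CL=\CM^2$ and $M=\CM_S$.

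By \eqref{eq:form}, the polarization induces a perfect horizontal alternating form $\psi$ on $\ov\CH=\CH_S/\Pi\CH_S$. Hence $\det\ov\CH$ and $\det\CH_S\simeq(\det\ov\CH)^2$ are trivial, and $\det M^\perp\simeq M$. By \eqref{eq:FN} there is an exact sequence
\[
0\to M^\perp\xrightarrow{\ \Pi\ }\CF_S\to M\to0.
\]
Thus $L=M^2\simeq\det\CF_S$. It is ample by Lemma \ref{lem:ample}, and so $\CL$ is ample.

For a local generator $s$ of $M$ we have $\psi(s,s)=0$. So $s\otimes s\mapsto\psi(s,\nabla s)$ defines an $\CO_S$-linear map $\theta\colon L\to\Omega^1_S$. By Lemma \ref{lem:local}, the connection induces an isomorphism $T_S\simeq M^{-1}\otimes(\ov\CH/M)$. The dual of $\theta$ is its composite with the surjection onto $M^{-1}\otimes(\ov\CH/M^\perp)=L^{-1}$. So $\theta$ is a subbundle, and Corollary \ref{cor:cartier} completes the proof.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Counterexamples in all dimensions and degrees}

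\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose an even $n\geq4$ with $n-1\geq d$, and take $(\CS,\CL)$ and $r$ from Theorem \ref{thm:U}. On $\CS\times_O\BP^{i-2}_O$ consider the ample line bundle $\CL^{p^r}\boxtimes\CO(i-1)$. Since $H^{i-2}(\BP^{i-2}_k,\CO(1-i))\neq0$, the K\"unneth formula shows that its inverse has nonzero $H^i$ on the special fiber. This gives an example of some relative dimension $d'\geq d$.

Suppose that $(\CX',\CL')$ is an example of relative dimension $d'>d$, with special fiber $(X',L')$. For large $m$, Bertini's theorem gives a smooth connected divisor $D\in|L'^m|$, and its equation lifts to $\CX'$ by Serre vanishing. The lifted divisor is smooth and projective over $O$, with geometrically connected fibers. For large $m$ we also have $H^i(X',L'^{-m-1})=0$, because $i<d'$. Hence $H^i(X',L'^{-1})$ injects into $H^i(D,L'^{-1})$, and we obtain an example of relative dimension $d'-1$. We conclude by descending induction.
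\end{proof}

\subsection{Torsion and non-liftable modular forms}

\begin{proof}[Proof of Corollary \ref{cor:forms}]
(1) By Serre duality, $H^j(S,L^3)$ is dual to $H^{3-j}(S,L^{-1})$. By Theorem \ref{thm:D}, it vanishes for $j\geq2$ and is nonzero for $j=1$. Multiplication by $\pi$ gives exact sequences
\[
0\to H^j(\CS,\CL^3)\otimes_Ok\to H^j(S,L^3)\to H^{j+1}(\CS,\CL^3)[\pi]\to0.
\]
The case $j=2$ and Nakayama's lemma give $H^2(\CS,\CL^3)=0$. The case $j=1$ then gives $H^1(\CS,\CL^3)\neq0$. This module is torsion, by Kodaira vanishing on the generic fiber. Finally, the case $j=0$ shows that the cokernel of the reduction map is $H^1(\CS,\CL^3)[\pi]\neq0$.

(2) The form $\theta$ is a nonzero element of $H^0(S,\Omega^1_S\otimes L^{-1})$. If $S$ lifted to $W_2(k)$, this would contradict \eqref{eq:DI}.
\end{proof}

\begin{remark}
Theorem \ref{thm:D} applies to every connected finite \'etale cover of $\CS$. So the torsion in Corollary \ref{cor:forms} cannot be removed by raising the level away from $p$.
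\end{remark}

\begin{thebibliography}{YZZ3}

\bibitem[BBM]{BBM} P.~Berthelot, L.~Breen, W.~Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, Springer, 1982.

\bibitem[DI]{DI} P.~Deligne, L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987), 247--270.

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{The moduli spaces of principally polarized abelian varieties with $\Gamma_0(p)$-level structure}, J. Algebraic Geom. 2 (1993), 667--688.

\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[HPR]{HPR} X.~He, G.~Pappas, M.~Rapoport, \emph{Good and semi-stable reductions of Shimura varieties}, J. \'Ec. polytech. Math. 7 (2020), 497--571.

\bibitem[Ka1]{Ka1} N.~Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970), 175--232.

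\bibitem[Ka2]{Ka2} N.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972), 1--118.

\bibitem[Ko]{Ko} R.~Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992), 373--444.

\bibitem[LS]{LS} K.-W.~Lan, J.~Suh, \emph{Vanishing theorems for torsion automorphic sheaves on compact PEL-type Shimura varieties}, Duke Math. J. 161 (2012), 1113--1170.

\bibitem[La]{La} W.~E.~Lang, \emph{Examples of liftings of surfaces and a problem in de Rham cohomology}, Compositio Math. 97 (1995), 157--160.

\bibitem[LR]{LR} N.~Lauritzen, A.~P.~Rao, \emph{Elementary counterexamples to Kodaira vanishing in prime characteristic}, Proc. Indian Acad. Sci. Math. Sci. 107 (1997), 21--25.

\bibitem[Li]{Li} S.~Li, \emph{Integral $p$-adic Hodge filtrations in low dimension and ramification}, J. Eur. Math. Soc. 24 (2022).

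\bibitem[MB]{MB} L.~Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque 129 (1985).

\bibitem[Muk]{Muk} S.~Mukai, \emph{Counterexamples to Kodaira's vanishing and Yau's inequality in positive characteristics}, Kyoto J. Math. 53 (2013), 515--532.

\bibitem[Mum]{Mum} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[PR]{PR} G.~Pappas, M.~Rapoport, \emph{Local models in the ramified case. III. Unitary groups}, J. Inst. Math. Jussieu 8 (2009), 507--564.

\bibitem[Pe]{Pe} A.~Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, preprint, 2023.

\bibitem[RZ]{RZ} M.~Rapoport, Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, Princeton University Press, 1996.

\bibitem[Ra]{Ra} M.~Raynaud, \emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$}, in: C.~P.~Ramanujam---a tribute, Tata Inst. Fund. Res. Studies in Math. 8, Springer, 1978, 273--278.

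\bibitem[SGA7]{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.

\bibitem[Ta]{Ta} H.~Tango, \emph{On the behavior of extensions of vector bundles under the Frobenius map}, Nagoya Math. J. 48 (1972), 73--89.

\bibitem[To]{To} B.~Totaro, \emph{The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen--Macaulay}, J. Algebraic Geom. 28 (2019), 751--771.

\bibitem[YZZ1]{YZZ1} J.~Yang, I.~Zachos, Z.~Zhao, \emph{On $p$-adic integral moduli schemes and local models for PEL type D}, arXiv:2602.23813.

\bibitem[YZZ2]{YZZ2} J.~Yang, I.~Zachos, Z.~Zhao, \emph{On semi-stable integral models for Shimura varieties}, arXiv:2608.07105.

\bibitem[YZZ3]{YZZ3} J.~Yang, I.~Zachos, Z.~Zhao, \emph{Regular integral models of Shimura varieties and a conjecture of Pappas}, arXiv:2610.09475.

\end{thebibliography}

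\end{document}
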